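# Images of abelian varieties with quotient singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the normal projective varieties with quotient singularities that are images of abelian varieties. They are the finite quotients, free in codimension one, of products of an abelian variety and weighted projective spaces. The map from the abelian variety need not be Galois. The main new tool is that nefness and ampleness of the tangent bundle descend along finite surjective morphisms. We also extend Lazarsfeld's theorem on images of $\mathbb P^n$ to quotient singularities, and show that every normal surface dominated by $\mathbb P^2$ is a quotient of $\mathbb P^2$.

## 1. Introduction

We work over $\mathbb C$. A finite surjective morphism of normal varieties is *quasi-étale* if it is étale in codimension one.

### Previous results

Let $J$ be the Jacobian of Klein's quartic and $G_{336}$ its group of automorphisms as a principally polarized abelian variety. Markushevich and Moreau [MM1, Theorem 4.3] proved that $X=J/G_{336}$ has the following property.

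> **(K)** The smooth locus $X_{\rm reg}$ is simply connected. The singular locus consists of an isolated point of type $\frac17(1,2,4)$ and a rational curve. Along the curve the type is $\frac12(1,0,1)$, except at one point of type $\frac14(1,2,3)$.

They conjectured that $X\cong\mathbb P(1,2,4,7)$. The strongest related results that I know are these.

* **Galois quotients.** The conjecture was proved in [MM2] by computing invariant theta functions. Rains [R] then proved the full Bernstein–Schwarzman conjecture [BS]: the quotient of $\mathbb C^n$ by an irreducible complex crystallographic reflection group is a weighted projective space. His proof is case by case and partly by computer. He lists a classification-free proof as an open problem.
* **Smooth images.** Extending Debarre [D], Hwang and Mok [HM] showed that a Fano manifold of Picard number one which is an image of an abelian variety is $\mathbb P^n$. Demailly, Hwang and Peternell [DHP] showed that every smooth image has an étale cover which is a product of an abelian variety and projective spaces. Lazarsfeld [L1] showed that a smooth positive-dimensional image of $\mathbb P^n$ is $\mathbb P^n$.
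* **Singular images.** Liu [Liu] recently gave a smoothness criterion for Fano varieties with quotient singularities that are images of abelian varieties. Gurjar, Pradeep and Zhang [GPZ] proved that a normal *Gorenstein* surface which is an image of $\mathbb P^2$ is a quotient $\mathbb P^2/G$, with one possible exception $V_8'$.
* **Orbifolds.** Li and Zhou [LZ] extended Mori's theorem [Mo]: an orbifold with ample tangent bundle is a finite quotient of a weighted projective space.

### New results

Our main theorem assumes neither that the map is Galois nor that the image is smooth.

**Theorem A.** *Let $X$ be a normal projective variety with quotient singularities. The following are equivalent.*

1. *There is a surjective morphism from an abelian variety onto $X$.*
2. *$X\cong (B\times P_1\times\dots\times P_r)/G$, where $B$ is an abelian variety (possibly a point), the $P_i$ are weighted projective spaces ($r\ge0$), and $G$ is a finite group acting freely in codimension one.*

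*If these hold and $X_{\rm reg}$ is simply connected, then $X$ is a product of weighted projective spaces.*

**Theorem B.** *Let $f:Y\to X$ be a finite surjective morphism from a smooth projective variety to a normal projective variety with quotient singularities. If $T_Y$ is nef (resp. ample), then the orbifold tangent bundle of $X$ is nef (resp. ample).*

**Corollary C.** *Every normal projective threefold which satisfies (K) and is an image of an abelian variety is isomorphic to $\mathbb P(1,2,4,7)$.*

**Corollary D.** *A positive-dimensional normal projective image of $\mathbb P^n$ with quotient singularities is a quotient of a weighted projective space by a finite group acting freely in codimension one. Every normal projective surface which is an image of $\mathbb P^2$ is isomorphic to $\mathbb P^2/G$ for a finite group $G\subset\mathrm{PGL}_3$.*

Corollary D removes the Gorenstein hypothesis from [GPZ]. It also excludes $V_8'$, which is shown there not to be a quotient of $\mathbb P^2$.

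The Bernstein–Schwarzman conjecture is a special case of Theorem A (§7), so it receives a classification-free proof. We do not treat Rains's results in positive characteristic, his tables of weights, or his refinement for equivariant line bundles.

## 2. Conventions

Let $X$ be a normal projective variety of dimension $n\geq1$ with quotient singularities, and fix an ample line bundle $H$ on it. Let $\mathcal X\to X$ be the canonical stack [FMN, §4]. This is a smooth proper Deligne–Mumford stack with coarse space $X$, and it is isomorphic to $X$ over $X_{\rm reg}$. The *orbifold tangent bundle* is $T=T_{\mathcal X}$.

A finite surjection $f:Y\to X$ of degree $d$, with $Y$ smooth, lifts to $\mathcal X$ [FMN, Theorem 4.6]. We also write $f$ for the lift, which is finite and flat of degree $d$. The bundle $T$ is called nef or ample if $f^*T$ is.

The variety $X$ is $\mathbb Q$-factorial. By purity of the branch locus, its quasi-étale covers again have quotient singularities. The smooth locus of a weighted projective space is simply connected.

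**Lemma 2.1.** *Let $Z\to W$ be a finite surjection from a normal variety to a smooth variety. Suppose that a Deligne–Mumford stack $\mathcal M$ maps onto $Z$ and that $\mathcal M\to W$ is smooth. Then $Z\to W$ is étale.*

*Proof.* Through every point of $Z$ there is a local holomorphic section of $Z\to W$. Since $Z$ is locally irreducible and $\dim Z=\dim W$, its image is the whole germ of $Z$. ∎

## 3. Proof of Theorem B

We take norms of symmetric tensors on $Y$ and show that they vanish to small order. This gives an inequality for the positivity of $T$ in terms of itself. The idea is suggested by Demailly's regularization of currents, where the loss of positivity is a Lelong number times a curvature bound for the tangent bundle.

A *test pair* $(\varphi,Q)$ consists of a morphism $\varphi:C\to\mathcal X$ from a smooth projective curve, nonconstant in $X$, and a line bundle quotient $\varphi^*T\to Q$. Put
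$$\mu=\inf_{(\varphi,Q)}\frac{\deg Q}{\deg\varphi^*H}.$$
Every $\varphi$ lifts to $Y$ after a finite cover of $C$. So, for rational $c$, the twisted bundle $f^*T\langle-cf^*H\rangle$ is nef exactly when $c\le\mu$. Thus $\mu$ is finite, $T$ is nef if and only if $\mu\ge0$, and $T$ is ample if and only if $\mu>0$. Symmetric powers of nef twisted bundles are nef [L2, §6.2]. Hence, for a line bundle $L$ on $C$,
$$\operatorname{Hom}(\operatorname{Sym}^k\varphi^*T,L)\ne0\quad\Longrightarrow\quad\deg L\ge k\mu\deg\varphi^*H.\tag{1}$$

Choose integers $m\geq1$ and $r$ such that $\operatorname{Sym}^mT_Y\otimes f^*H^{-r}$ is globally generated. Put $b=r/m$ and $d=\deg f$. We will prove
$$\mu\ge\min(b,db).\tag{2}$$
This implies the theorem. If $T_Y$ is nef, $b$ can be any negative rational number. If $T_Y$ is ample, $b$ can be taken positive.

Let $v$ run through a basis of the global sections of $\operatorname{Sym}^mT_Y\otimes f^*H^{-r}$. Work in an analytic chart $U\subset\mathbb C^n$ of $\mathcal X$ on which $H$ is trivial. The manifold $Y\times_{\mathcal X}U$ is étale over $Y$ and finite flat over $U$.

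For $x\in U$ and $\xi\in T_x^*$, let $\sigma_j(v)(x,\xi)$ be the $j$-th elementary symmetric function of the $d$ numbers
$$v(df_y^*\xi),\qquad y\in f^{-1}(x),$$
counted with multiplicity. Up to sign, these are the coefficients of a characteristic polynomial for a finite flat map. They are therefore holomorphic, and they glue to sections
$$\sigma_j(v)\in H^0(\mathcal X,\operatorname{Sym}^{jm}T\otimes H^{-jr}),\qquad1\le j\le d.$$
For $\xi\ne0$, put
$$\kappa(x,\xi)=\min_{v,j}\frac{\operatorname{mult}_{(x,\xi)}\sigma_j(v)}{jm},$$
where multiplicities are taken on the total space of the cotangent bundle.

**Lemma 3.1.** *We have $\kappa(x,\xi)\le1-1/d$. If $(v,j)$ attains the minimum, then the lowest-order Taylor term of $\sigma_j(v)$ at $(x,\xi)$ involves only the base variables.*

*Proof.* Consider a line $(x+tw,\xi+t\eta)$ with $\langle\xi,w\rangle\ne0$. The $d$ preimages of $x+tw$, counted with multiplicity, are Puiseux arcs $y_i(t)$. Each is holomorphic in $t^{1/e_i}$ for some $e_i\le d$. Put
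$$\theta_i(t)=df^*_{y_i(t)}(\xi+t\eta).$$
Differentiating $f(y_i(t))=x+tw$ gives
$$\langle\theta_i(t),y_i'(t)\rangle=\langle\xi+t\eta,w\rangle.$$
The right side has order $0$ in $t$, and $\operatorname{ord}_ty_i'\ge1/e_i-1$. Hence $\operatorname{ord}_t\theta_i\le1-1/d$.

The contribution of $\eta$ to $\theta_i$ has order at least $1$. So neither the number $\nu(w)=\min_i\operatorname{ord}_t\theta_i$ nor the covectors $c_i=\lim_{t\to0}t^{-\nu(w)}\theta_i(t)$ depend on $\eta$. Writing $E_j$ for the elementary symmetric polynomials, we obtain
$$\sigma_j(v)(x+tw,\xi+t\eta)=t^{jm\nu(w)}E_j\big(v(c_1),\dots,v(c_d)\big)+\text{higher-order terms}.$$
Some $c_i$ is nonzero. By global generation some $v(c_i)$ is nonzero, so one of the displayed coefficients is nonzero.

Multiplicities are the orders of vanishing along a general line. Therefore $\nu(w)=\kappa(x,\xi)$ for general $w$, which proves the bound. The second assertion follows because the displayed coefficients do not depend on $\eta$. ∎

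Now let $(\varphi,Q)$ be a test pair. It defines a map $\tilde\varphi:C\to\mathbb P(T)$, to the bundle of one-dimensional quotients, with $\tilde\varphi^*\mathcal O(1)=Q$. The function $\kappa$ descends to $\mathbb P(T)$ and takes finitely many values. Let $\nu$ be its minimum along $\tilde\varphi(C)$, attained at some point by $(v,j)$. Put $k=jm\nu$.

View $\sigma_j(v)$ as a section of $\mathcal O(jm)\otimes H^{-jr}$ on $\mathbb P(T)$. It has multiplicity at least $k$ at every point of $\tilde\varphi(C)$, with equality somewhere. Its Taylor terms of order $k$ thus form a nonzero section of
$$\tilde\varphi^*\operatorname{Sym}^k\Omega_{\mathbb P(T)}\otimes Q^{jm}\otimes\varphi^*H^{-jr}.$$
Wherever this section is nonzero, $(v,j)$ attains the minimum defining $\kappa$. By Lemma 3.1 the section lies in the subbundle
$$\operatorname{Sym}^k\varphi^*\Omega_{\mathcal X}\otimes Q^{jm}\otimes\varphi^*H^{-jr}.$$
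Applying (1) and dividing by $jm\deg\varphi^*H$, we get
$$\frac{\deg Q}{\deg\varphi^*H}\ge b+\nu\mu,\qquad0\le\nu\le1-\frac1d.$$
Take the infimum over test pairs. If $\mu\ge0$, we get $\mu\ge b$. If $\mu<0$, we get $\mu\ge b+(1-1/d)\mu$, that is, $\mu\ge db$. This proves (2) and Theorem B. ∎

## 4. Recognizing weighted projective spaces

The method of this section is due to Mori [Mo] and, for orbifolds, to Li and Zhou [LZ]. We need a weaker hypothesis than ampleness of $T$, so we give the proof in full.

Let $\mathcal C_\ell$ be the stack $\mathbb P(1,\ell)$, with coordinates $(u,v)$ of weights $(1,\ell)$. The point $\infty=\{u=0\}$ has stabilizer $\mu_\ell$ and ideal sheaf $\mathcal O(-1)$. Its complement is $\mathbb A^1$, with coordinate $z=v/u^\ell$. Each point of $\mathbb A^1$ has ideal sheaf $\mathcal O(-\ell)$.

A *teardrop* is a representable morphism $\varphi:\mathcal C_\ell\to\mathcal X$, for some $\ell\geq1$, whose coarse map $\mathbb P^1\to X$ is nonconstant. Its degree is the $H$-degree of the coarse map. We use three known results.

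* **(T1)** Every vector bundle on $\mathcal C_\ell$ is a sum of line bundles $\mathcal O(a_i)$ [MT]. It is nef (resp. ample) when all $a_i\ge0$ (resp. all $a_i\ge1$). By Serre duality, $H^1(\mathcal O(a))=0$ for $a\ge-\ell$.
* **(T2)** If $-K_X$ is ample, a teardrop exists [LZ, Proposition 2.6].
* **(T3)** The one-pointed genus-zero twisted stable maps to $\mathcal X$ of a given degree $\delta$ form a proper Deligne–Mumford stack $\mathcal K$, quasi-finite over $\overline{\mathcal M}_{0,1}(X,\delta)$ [AV, Theorem 1.4.1].

Assume $-K_X$ is ample. Let $\delta$ be the least degree of a teardrop, with $\ell$ allowed to vary. Teardrops of degree $\delta$ are called *minimal*.

For this $\delta$, **every map in $\mathcal K$ has irreducible domain.** Indeed, a reducible domain is a tree with at least two end components. One of them is unmarked. By stability it is not contracted, so it is a teardrop and carries the whole degree $\delta$. Another end component is then contracted and has at most two special points, contradicting stability.

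Consequently
$$\mathcal K=\coprod_\ell[\mathcal H_\ell/\mathrm{Aff}],$$
where $\mathcal H_\ell$ is the stack of minimal teardrops with domain $\mathcal C_\ell$, and $\mathrm{Aff}$ is the affine group of the $z$-line.

**Proposition 4.1.** *Suppose that $n\ge2$, that $-K_X$ is ample, and that $\varphi^*T$ is ample for every minimal teardrop $\varphi$. Then there is a quasi-étale morphism $P\to X$ from a weighted projective space.*

*Proof.* Fix a minimal teardrop $\varphi_0:\mathcal C_\ell\to\mathcal X$ and put $y=\varphi_0(0,1)$. Consider pairs consisting of $\varphi\in\mathcal H_\ell$ and an isomorphism $\varphi(0,1)\cong y$. An automorphism of $\varphi$ which is trivial at one point is trivial, so these pairs form an algebraic space. Let $M$ be its connected component through $\varphi_0$.

The homomorphism $\mu_\ell\to\operatorname{Aut}(y)$ is constant on $M$. Thus $M$ parametrizes maps with a fixed restriction to $\{u=0\}$. By ampleness and (T1),
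$$H^1(\varphi^*T(-1))=H^1(\varphi^*T(-1-\ell))=0.\tag{3}$$
So $M$ is smooth, with tangent space $H^0(\varphi^*T(-1))$.

Let $\mathbf G=\mathbb G_a\rtimes\mathbb G_m$ be the group generated by
$$h_b(u,v)=(u,v+bu^\ell),\qquad g_\lambda(u,v)=(\lambda u,v).$$
It fixes $(0,1)$ and acts on $M$ by precomposition. The morphism $y:\operatorname{Spec}\mathbb C\to\mathcal X$ is finite, and $\mathbf G\to\mathrm{Aff}$ is surjective with kernel $\mu_\ell$. Hence $[M/\mathbf G]\to\mathcal K$ is proper and quasi-finite, and $[M/\mathbf G]$ is a proper Deligne–Mumford stack. In particular, $\mathbf G$ acts with finite stabilizers.

*Step 1: $\dim M=n+1$.* By (3), evaluation at $z=0$ is a smooth morphism $M\to\mathcal X$. Let $e:M\to X$ be the induced map. It is $\mathbb G_m$-invariant, so its fibres have dimension at least one.

Suppose the fibre over a general point $x\neq y$ has dimension at least two. Each $\mathbf G$-orbit meets this fibre in dimension at most one. So the fibre contains a curve whose image in $\overline{\mathcal M}_{0,1}(X,\delta)$ is not a point. Complete this family in $\mathcal K$ after a finite base change. We obtain a $\mathbb P^1$-bundle $S\to C$ over a smooth projective curve, with a map $S\to X$ contracting two sections to $x$ and $y$.

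Take an ample divisor on $X$ missing $x$ and $y$. After another base change, its preimage in $S$ contains a third section, disjoint from the first two. Three disjoint sections trivialize the bundle, so $S=C\times\mathbb P^1$ with $C\times\{\infty\}$ contracted. By the rigidity lemma, $S\to X$ factors through $\mathbb P^1$. The family is then constant, a contradiction.

*Step 2: $M/\mathbb G_a\cong\mathbb C^n\setminus0$.* Choose formal coordinates $x_1,\dots,x_n$ on $\mathcal X$ at $y$ which diagonalize $\mu_\ell$. By equivariance there are integers $1\le w_i\le\ell$ and regular functions $\tau_i$ on $M$ with
$$x_i(\varphi(u,1))=\tau_i(\varphi)u^{w_i}+O(u^{w_i+\ell}).$$
The differential of $\tau=(\tau_i):M\to\mathbb C^n$ is restriction of sections of $\varphi^*T(-1)$ to $\{u^\ell=0\}$. It is surjective by (3).

The function $\tau_i$ has weight $w_i$ for $\mathbb G_m$. It is $\mathbb G_a$-invariant, because $h_b$ replaces the local parameter $u$ by $u(1+bu^\ell)^{-1/\ell}$.

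The group $\mathbb G_a$ acts freely, so $N=M/\mathbb G_a$ is a smooth algebraic space of dimension $n$. The induced map $N\to\mathbb C^n$ is étale and equivariant. Its fibre over $0$ is finite and $\mathbb G_m$-invariant, hence empty, since stabilizers are finite.

The stack $[N/\mathbb G_m]$ is proper and $[(\mathbb C^n\setminus0)/\mathbb G_m]$ is separated. So $N\to\mathbb C^n\setminus0$ is proper, hence finite étale. Since $n\ge2$, it is an isomorphism.

*Step 3: construction of $P\to X$.* We have $h_bg_\lambda=g_\lambda h_{\lambda^\ell b}$. So the obstruction to a $\mathbb G_m$-equivariant section of the $\mathbb G_a$-torsor $M\to N$ lies in the part of $H^1(\mathbb C^n\setminus0,\mathcal O)$ of weighted degree $\ell$. This cohomology group is zero for $n\ge3$ and has only negative degrees for $n=2$.

Choose an equivariant section $c\mapsto\varphi_c$. Then $(c,b)\mapsto\varphi_c\circ h_b$ identifies $M$ with $(\mathbb C^n\setminus0)\times\mathbb C$, with weights $(w_1,\dots,w_n,\ell)$. Moreover $e(c,b)$ is the value of $\varphi_c$ at $z=b$. Thus $e$ descends to
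$$P\setminus\{o\}\to X,\qquad P=\mathbb P(w_1,\dots,w_n,\ell),\quad o=(0:\dots:0:1).$$
For $c$ in the unit sphere, $e(c,b)\to y$ uniformly as $b\to\infty$. So the map extends continuously to $o$. By normality the extension is holomorphic, hence a morphism $P\to X$.

This morphism is dominant and $P$ has Picard number one, so it is finite. By Lemma 2.1 it is étale over $X_{\rm reg}\setminus\{y\}$. ∎

## 5. Minimal teardrops on an image of an abelian variety

**Proposition 5.1.** *Let $f:A\to X$ be a finite surjection from an abelian variety. Suppose that $-K_X$ is ample, that $X_{\rm reg}$ is simply connected, and that every nonzero nef class in $N^1(X)_{\mathbb Q}$ is ample. Then $\varphi^*T$ is ample for every minimal teardrop $\varphi$.*

*Proof.* By Theorem B, $T$ is nef. By (T1), $\mathcal H_\ell$ is smooth with tangent spaces $H^0(\varphi^*T)$, and evaluation at any non-stacky point of $\mathcal C_\ell$ is a smooth map to $\mathcal X$. Fix a connected component $\mathcal H$ of $\mathcal H_\ell$, and put $d=\deg f$.

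*Step 1: the general fibre of the evaluation map $\mathcal H\times\mathbb A^1\to X$ is irreducible.* Let $\mathcal U$ be the universal curve over $[\mathcal H/\mathrm{Aff}]$. It is smooth, irreducible and proper. If $\ell>1$, representability forces $\infty$ to map into $\operatorname{Sing}X$. So in all cases $\mathcal U\to X$ is smooth over $X_{\rm reg}$.

By Lemma 2.1, the finite part of its Stein factorization is étale over $X_{\rm reg}$, hence trivial. The fibres over $X_{\rm reg}$ are therefore smooth and connected. The claim follows because $\mathcal H\times\mathcal C_\ell\to\mathcal U$ is a torsor under the connected group $\mathrm{Aff}$.

*Step 2: block sums are constant.* Let $X^\circ\subset X_{\rm reg}$ be the open set over which $f$ is étale. Take a general $\psi\in\mathcal H$ and a point $z$ with $\psi(z)\in X^\circ$. The irreducible components of the curve $\mathbb P^1\times_{\psi,X}A$ partition the $d$ points of $f^{-1}(\psi(z))$ into *blocks*. The sum in $A$ of the points of a block is independent of $z$, because every rational map $\mathbb P^1\dashrightarrow A$ is constant.

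On a dense open substack $\mathcal H^\circ$, the number $k$ of blocks is constant and the block sums define a morphism
$$\Sigma:\mathcal H^\circ\to\operatorname{Sym}^kA.$$
We claim that $\Sigma$ is constant.

Let $W\subset X\times\operatorname{Sym}^kA$ be the closure of the set of pairs $(\psi(z),\Sigma(\psi))$. It is irreducible. Each partition of $\{1,\dots,d\}$ into $k$ blocks defines, by summation, a map from the $d$-fold fibre product $A\times_X\dots\times_XA$ to $X\times\operatorname{Sym}^kA$. The union of the images of these maps contains $W$. Hence $W\to X$ is finite.

By Step 1, $W\to X$ is birational. Since $X$ is normal, $W$ is the graph of a morphism $X\to\operatorname{Sym}^kA$. This morphism contracts every teardrop in $\mathcal H^\circ$. The pullback of an ample class is therefore nef but not ample, hence zero. So the morphism is constant, and so is $\Sigma$.

*Step 3: there is no trivial summand.* Suppose $\varphi\in\mathcal H$ and $\varphi^*T$ is not ample. Since it is nef, it has a summand $\mathcal O$. Let $\xi\in H^0(\varphi^*\Omega_{\mathcal X})$ be the projection onto this summand.

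A general small disc $\Delta$ through $\varphi$, in a chart of $\mathcal H$, gives a family $\Phi:\mathcal C_\ell\times\Delta\to\mathcal X$ with the following properties:

* $\Phi_0=\varphi$, and $\Phi_t\in\mathcal H^\circ$ for $t\ne0$;
* the section $w=\partial_t\Phi|_{t=0}$ pairs with $\xi$ to a nonzero constant $\langle\xi,w\rangle$.

The fibre product $(\mathcal C_\ell\times\Delta)\times_{\mathcal X}A$ is a complex space, because $\Phi$ is representable. It is finite and flat over $\mathcal C_\ell\times\Delta$. Make a base change $t=s^m$, with $m$ sufficiently divisible, and normalize. The central fibre becomes generically reduced. Being a Cartier divisor on a normal surface, it is then reduced.

After shrinking the disc, choose a connected component $S$ with connected central fibre $S_0$. Then $H^0(\mathcal O_{S_0})=\mathbb C$. Filtering by powers of $s$ gives
$$H^0(S,\mathcal O_S/s^m)=\mathbb C[s]/(s^m).\tag{4}$$
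For small $s\ne0$, the fibre $S_s$ is smooth and connected. It is therefore the normalization of one irreducible component of $\mathbb P^1\times_{\Phi_t,X}A$.

Regard $\xi$ as a section of $\Phi^*\Omega_{\mathcal X}$ modulo $t$. Pull it back to $S$ and apply $df^*:f^*\Omega_{\mathcal X}\to\Omega_A$. Since $\Omega_A$ is trivial, (4) shows that the result is a polynomial $\beta(s)$, taken modulo $s^m$, with coefficients in $H^0(A,\Omega_A)$.

Since $S_0$ is reduced, there is $z_0\in\mathbb A^1$ such that $S$ is étale over the point $(z,s)=(z_0,0)$. The points of $S$ over $(z_0,s)$ give holomorphic arcs $a_1(s),\dots,a_p(s)$ in $A$, with $p\geq1$. For $s\ne0$ their sum is a block sum of $\Phi_t$. By Step 2 it lies in a fixed finite set, so
$$\sum_ja_j'(s)=0.\tag{5}$$

Work in a chart of $\mathcal X$ at $\varphi(z_0)$. Put $x(t)=\Phi(z_0,t)$, and regard $\xi_0=\xi(z_0)$ as a constant covector. Then
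$$f(a_j(s))=x(s^m),\qquad df^*_{a_j(s)}\xi_0=\beta(s)+O(s^m).$$
Differentiate the first equation and pair it with $\xi_0$:
$$m\,s^{m-1}\langle\xi,w\rangle=\langle\beta(s),a_j'(s)\rangle+O(s^m).$$
Summing over $j$ and using (5), we get $pm\,s^{m-1}\langle\xi,w\rangle=O(s^m)$. This contradicts $\langle\xi,w\rangle\ne0$. ∎

## 6. Splitting

The next proposition reduces Theorem A to the situation of §5. For smooth $X$, compare [DHP].

**Proposition 6.1.** *Let $f:A\to X$ be a finite surjection from an abelian variety. Suppose some nef class in $N^1(X)_{\mathbb Q}$ is neither zero nor ample. Then there is a quasi-étale morphism $X_1\times X_2\to X$, where each $X_i$ is a positive-dimensional normal projective variety with quotient singularities and is a finite image of an abelian variety.*

*Proof.* Necessarily $n\geq2$. Write $A=V/\Lambda$ and $h=f^*H$. The polarization $h$ identifies $\mathrm{NS}(A)_{\mathbb Q}$ with the self-adjoint elements of $\operatorname{End}(A)_{\mathbb Q}$ acting on $V$ [BL, §5.2]. Under this identification $h=1$, and nef classes are the positive semidefinite operators. The top self-intersection of a class $\gamma$ is $(h^n)\det\gamma$. Put $\mathcal N=f^*N^1(X)_{\mathbb R}$.

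*Step 1: if $\gamma\in\mathcal N$ is positive definite, then $\gamma^{-1}\in\mathcal N$.* By the Hodge index theorem, the form $(\beta\cdot D\cdot h^{n-2})$ is nondegenerate on $\mathcal N$. So there is $\beta\in\mathcal N$ with
$$(\gamma^{n-1}\cdot D)=(\beta\cdot D\cdot h^{n-2})$$
for all $D\in\mathcal N$. Since $X$ is $\mathbb Q$-factorial, the projection formula extends this equality to all $D\in\mathrm{NS}(A)_{\mathbb R}$. Polarizing the determinant, it reads
$$(n-1)\det(\gamma)\operatorname{tr}(\gamma^{-1}D)=\operatorname{tr}(\beta)\operatorname{tr}(D)-\operatorname{tr}(\beta D).$$
The operator $\gamma^{-1}$ belongs to $\mathrm{NS}(A)_{\mathbb R}$, on which the trace form is positive definite. Hence
$$(n-1)\det(\gamma)\,\gamma^{-1}=\operatorname{tr}(\beta)\,1-\beta\in\mathcal N.$$

*Step 2: two fibrations compatible with $f$.* Let $\alpha\in\mathcal N$ be the pullback of the given nef class. The orthogonal projection onto $\ker\alpha$ is
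$$p=\lim_{t\to+\infty}(1+t\alpha)^{-1}.$$
By Step 1, both $p$ and $1-p$ lie in $\mathcal N$. The kernel and image of $\alpha$ are tangent to complementary nonzero abelian subvarieties $B_1$ and $B_2$. After an isogeny we may assume $A=B_1\times B_2$.

An irreducible curve $\Gamma\subset A$ is contracted by the projection to $B_2$ if and only if $(1-p)\cdot\Gamma=0$. Since $1-p$ comes from $X$, this condition depends only on $f(\Gamma)$. Therefore:

$(*)$ For each $c\in B_2$, the set $f^{-1}(f(B_1\times\{c\}))$ has finite image in $B_2$. The same holds with the factors exchanged.

*Step 3: the factors.* By noetherianity there are $c_1,\dots,c_k\in B_2$, with $k\geq1$, such that the equalities $f(b,c_i)=f(b',c_i)$ for all $i$ imply $f(b,\cdot)=f(b',\cdot)$. Let $X_1$ be the normalization of the image of the finite map
$$B_1\to X^k,\qquad b\mapsto(f(b,c_i))_i,$$
and let $q_1:B_1\to X_1$ be the induced map. Define $q_2:B_2\to X_2$ symmetrically. Then $f$ is constant on the fibres of $q_1\times q_2$. By normality it factors through a finite morphism $\pi:X_1\times X_2\to X$.

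Let $D\subset A$ be a prime divisor along which $f$ has ramification index $e>1$. Near a general point of $D$, the map $f$ is the quotient by a local automorphism $\sigma$ of order $e$ fixing $D$ pointwise. By $(*)$, we have $\sigma=\sigma_1\times\sigma_2$. Its fixed locus is a divisor, so one factor, say $\sigma_2$, is the identity.

Thus $f(\sigma_1b,c)=f(b,c)$ for $c$ in an open set, and hence for all $c\in B_2$. The map $B_1\to X^k$ is therefore $\sigma_1$-invariant. So is $q_1$, since normalization is generically injective. It follows that $q_1\times q_2$ already has ramification index $e$ along $D$. Hence $\pi$ is quasi-étale.

In particular, $X_1\times X_2$ has quotient singularities. A general fibre of its canonical stack over $X_2$ is smooth with coarse space $X_1$. So $X_1$ has quotient singularities, and likewise $X_2$. ∎

## 7. Proofs of the main results

### Theorem A

Suppose (2) holds. For an elliptic curve $E$ there are finite surjections
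$$E^k\to(\mathbb P^1)^k\to\mathbb P^k\to\mathbb P(a_0,\dots,a_k).$$
Taking products gives (1).

Conversely, let $f:A\to X$ be surjective. The kernel of the semipositive Hermitian form of $f^*H$ is tangent to an abelian subvariety $A_0$. A curve is contracted by $f$ exactly when it lies in a coset of $A_0$. Replacing $A$ by $A/A_0$, we may assume $f$ is finite.

Every quasi-étale cover $X'\to X$ is again a finite image of an abelian variety. Indeed, the normalization of a dominant component of $A\times_XX'$ is étale over $A$, by purity.

We show by induction on $n$ that $X$ has a quasi-étale cover of the form $B\times\prod P_i$. This is clear for $n\le1$. If some quasi-étale cover of $X$ has a rational nef class which is neither zero nor ample, Proposition 6.1 and induction finish the argument. Assume that no such cover exists.

The ramification divisor $R\sim_{\mathbb Q}-f^*K_X$ is effective on an abelian variety, hence nef. If $R=0$, then $f$ is quasi-étale and we are done. Otherwise $-K_X$ is nef and nonzero, hence ample.

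In this case $\pi_1(X_{\rm reg})$ is finite. To see this, note that the image of $\pi_1(f^{-1}(X_{\rm reg}))=\mathbb Z^{2n}$ has finite index in it. The corresponding quasi-étale cover $X'$ has finitely generated abelian $\pi_1(X'_{\rm reg})$. Since $X'$ has quotient singularities and $-K_{X'}$ is ample, Hodge theory and Kawamata–Viehweg vanishing give
$$b_1(X'_{\rm reg})=b_1(X')=2h^1(X',\mathcal O_{X'})=0.$$

We may therefore pass to a quasi-étale cover with simply connected smooth locus. By Propositions 5.1 and 4.1, this cover is a weighted projective space. The induction is complete.

The Galois closure of $B\times\prod P_i\to X$ is a quasi-étale cover of $B\times\prod P_i$. The $P_i$ have simply connected smooth loci, so this cover is $B'\times\prod P_i$ with $B'\to B$ étale. This proves (2). If $X_{\rm reg}$ is simply connected, the covering group is trivial and $B'$ is a point. ∎

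### The Bernstein–Schwarzman conjecture as a special case

Let $\Gamma$ be an irreducible complex crystallographic reflection group with translation lattice $\Lambda$. For each linear part $\rho$ of a reflection, the image of $\rho-1$ on $A=\mathbb C^n/\Lambda$ is an elliptic curve. These curves generate $A$, so $A$ is an abelian variety.

The quotient $X=\mathbb C^n/\Gamma$ has simply connected smooth locus because $\Gamma$ is generated by reflections (see the proof of [MM1, Theorem 4.3]). By Schur's lemma the invariant Hermitian form is unique up to scale, so $X$ has Picard number one. By Theorem A, $X$ is a weighted projective space.

### Corollary C

By Theorem A, $X$ is a product of weighted projective spaces. A nontrivial product of dimension three has a factor $\mathbb P^1$, so it has no isolated singular point. Hence $X=\mathbb P(a_0,a_1,a_2,a_3)$, and we may take the weights well formed.

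The local group at a point has order equal to the greatest common divisor of the weights of its nonzero coordinates. By (K), each $a_i$ lies in $\{1,2,4,7\}$. The loci where the order is divisible by $7$, $4$ and $2$ have dimensions $0$, $0$ and $1$. So exactly one weight is $7$, exactly one is $4$, and exactly two are even. The weights are $1,2,4,7$. ∎

### Corollary D

A nonconstant morphism from $\mathbb P^n$ is finite. The case $n=1$ is clear, so let $n\ge2$. By Theorem B, $T$ is ample, and hence so is $-K_X$. Proposition 4.1 gives a quasi-étale map $P\to X$. The preimage of $X_{\rm reg}$ has complement of codimension at least two in $P_{\rm reg}$, so it is simply connected. The map is therefore Galois, say $X=P/G_0$.

Now let $X$ be any normal surface which is an image of $\mathbb P^2$. A normal finite image of a smooth surface has quotient singularities [Br]. So $X=P/G_0$, where $P=\operatorname{Proj}S$ and $S=\mathbb C[x_0,x_1,x_2]$ has pairwise coprime weights $a_0,a_1,a_2$.

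Automorphisms of $P$ lift to graded automorphisms of its Cox ring $S$. The lifts of elements of $G_0$ form an extension $\widetilde G$ of $G_0$ by $\mathbb G_m$. This group is reductive, so we may choose the $x_i$ to span an invariant graded complement of $S_+^2$ in $S_+$. A weight greater than one occurs only once, so each $x_i$ with $a_i>1$ is an eigenvector of $\widetilde G$.

Put $x_i=u_i^{a_i}$. Every element of $\widetilde G$ then extends to a linear automorphism of $\mathbb C[u_0,u_1,u_2]$. The group of all such extensions has finite image $G$ in $\mathrm{PGL}_3$. This image maps onto $G_0$, with kernel the group of the Galois cover $\mathbb P^2\to P$. Hence $X=\mathbb P^2/G$. ∎

By the same result of Brieskorn, the hypothesis of quotient singularities in Theorem A is automatic for surfaces. We do not know whether it can be dropped in higher dimension.

## References

[AV] D. Abramovich, A. Vistoli, *Compactifying the space of stable maps*, J. Amer. Math. Soc. 15 (2002).

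[BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[Br] E. Brieskorn, *Rationale Singularitäten komplexer Flächen*, Invent. Math. 4 (1968).

[BS] J. Bernstein, O. Schwarzman, *Chevalley's theorem for the complex crystallographic groups*, J. Nonlinear Math. Phys. 13 (2006).

[D] O. Debarre, *Images lisses d'une variété abélienne simple*, C. R. Acad. Sci. Paris 309 (1989).

[DHP] J.-P. Demailly, J.-M. Hwang, T. Peternell, *Compact manifolds covered by a torus*, J. Geom. Anal. 18 (2008).

[FMN] B. Fantechi, E. Mann, F. Nironi, *Smooth toric Deligne–Mumford stacks*, J. Reine Angew. Math. 648 (2010).

[GPZ] R. V. Gurjar, C. R. Pradeep, D.-Q. Zhang, *On Gorenstein surfaces dominated by $\mathbb P^2$*, arXiv:math/0112242.

[HM] J.-M. Hwang, N. Mok, *Projective manifolds dominated by abelian varieties*, Math. Z. 238 (2001).

[L1] R. Lazarsfeld, *Some applications of the theory of positive vector bundles*, Lecture Notes in Math. 1092, Springer, 1984.

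[L2] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

[Liu] Z. Liu, *Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations*, arXiv:2610.20496.

[LZ] C. Li, Z. Zhou, *Minimal log discrepancy and orbifold curves*, arXiv:2502.11847.

[MM1] D. Markushevich, A. Moreau, *Action of the automorphism group on the Jacobian of Klein's quartic curve*, arXiv:2107.03745.

[MM2] D. Markushevich, A. Moreau, *Action of the automorphism group on the Jacobian of Klein's quartic curve II: Invariant theta functions*, Épijournal Géom. Algébrique 8 (2024), Art. 9.

[Mo] S. Mori, *Projective manifolds with ample tangent bundles*, Ann. of Math. 110 (1979).

[MT] J. Martens, M. Thaddeus, *Variations on a theme of Grothendieck*, Compos. Math. 152 (2016).

[R] E. M. Rains, *Quotients of abelian varieties by reflection groups*, arXiv:2303.04786.
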